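\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\BB{\mathcal B}
\def\EE{\mathcal E}
\def\FF{\mathcal F}
\def\GG{\mathcal G}
\def\HH{\mathcal H}
\def\II{\mathcal I}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\fM{\mathfrak M}
\def\Db{\mathrm{D}^{\mathrm{b}}}
\def\Dsg{\mathrm{D}_{\mathrm{sg}}}
\def\Hacm{\mathrm{Hilb}^{\mathrm{ACM}}(Y)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
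\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{ACM Surfaces on Cubic Fourfolds and Symplectic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal rationally connected quotient of every irreducible component of the Hilbert scheme of arithmetically Cohen--Macaulay surfaces in a smooth cubic fourfold is a product of moduli spaces of Bridgeland semistable objects in the Kuznetsov component, and that every such product occurs. For a non-special cubic fourfold we determine the Harder--Narasimhan types of the components and show that all of them are generically smooth. As a consequence, all these moduli spaces, including the associated K3 surfaces, can be constructed from Hilbert schemes of smooth curves.
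\end{abstract}

\maketitle

\section{Introduction}

Some of the best understood projective hyperk\"ahler manifolds come from the Hilbert scheme of a smooth complex cubic fourfold $Y$. The lines in $Y$ form a hyperk\"ahler fourfold $F_Y$, and the quartic scrolls in a general Pfaffian cubic form a K3 surface (see \cite{BD}). If $Y$ contains no plane, the maximal rationally connected (MRC) quotient of the space of twisted cubics is a hyperk\"ahler eightfold $M_Y$ (see \cite{LLSvS}). Elliptic quintics lead in the same way to a tenfold of O'Grady's type (see \cite{LPZ2}).

What these examples have in common is the Kuznetsov component $\Ku(Y)$, defined in \cite{Kuz} by
\[\Db(Y)=\langle\Ku(Y),\OO_Y,\OO_Y(1),\OO_Y(2)\rangle.\]
This category carries stability conditions $\sigma$ by \cite{BLMS}, and the moduli spaces $M_\sigma(v)$ of semistable objects give symplectic varieties of unbounded dimension (see \cite{BLMNPS,Sac}). Li, Pertusi and Zhao proved in \cite{LPZ1} that $F_Y$ and $M_Y$ are two of them. Each comparison of this kind has required a separate study of one family of subvarieties. It is natural to ask whether there is a general theorem which forces a Hilbert scheme of $Y$ to have a symplectic MRC quotient, and whether all the spaces $M_\sigma(v)$ arise in this way.

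In this paper we answer both questions. The class of subschemes to consider is that of \emph{arithmetically Cohen--Macaulay (ACM) surfaces}, the two-dimensional closed subschemes $S\subset Y$ whose homogeneous coordinate ring is Cohen--Macaulay. They form an open subscheme $\Hacm$ of the Hilbert scheme. In projective space, ACM subschemes of codimension two are determinantal by the Hilbert--Burch theorem, and Ellingsrud \cite{Ell} showed that their Hilbert scheme is smooth, with one unirational component for each Hilbert function. Our results describe what replaces this on a cubic fourfold.

The homogeneous ideal of $S$ defines an object $E_S\in\Ku(Y)$ (see Section \ref{sec:objects}). We fix a generic stability condition $\sigma$ (see Section \ref{sec:moduli}), and we give irreducible components their reduced structure. The main result has no hypothesis on $Y$ other than smoothness, and none on the degree or the singularities of the surfaces.

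\begin{thm}\label{thm:main}
Let $Y$ be a smooth cubic fourfold and let $\HH$ be any irreducible component of $\Hacm$. Let $v_1,\dots,v_r$ be the Mukai vectors of the Harder--Narasimhan factors of $E_S$, for $S\in\HH$ general. Sending $S$ to these factors defines a dominant rational map
\[\HH\dashrightarrow M_\sigma(v_1)\times\dots\times M_\sigma(v_r)\]
with unirational general fiber. This is the MRC fibration of $\HH$. In particular, the MRC quotient of $\HH$ is birational to a projective symplectic variety, possibly a point.
\end{thm}

There is no restriction on the factors.

\begin{thm}\label{thm:existence}
Let $Y$ be a smooth cubic fourfold. Every finite product of non-empty moduli spaces $M_\sigma(v_i)$ is the MRC quotient of an irreducible component of $\Hacm$ whose general member is a smooth connected surface and a smooth point of the Hilbert scheme.
\end{thm}

Assume now that $Y$ is \emph{non-special}, that is, $H^{2,2}(Y,\Z)$ has rank one; this holds for very general $Y$. Then the algebraic Mukai lattice is the root lattice $A_2$, and we normalize $\sigma$ so that its central charge is an isometry $A_2\otimes\R\to\C$. The \emph{type} of an object is the list of the Mukai vectors $v_1,\dots,v_r$ and of the phases $\phi_1>\dots>\phi_r$ of its Harder--Narasimhan factors. We call a type \emph{admissible} if, for every $i<r$,
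\begin{equation}\label{eq:admissible}
\phi_i-\phi_{i+1}\geq\tfrac12\qquad\text{or}\qquad (v_i,v_{i+1})=1.
\end{equation}

\begin{thm}\label{thm:classification}
Let $Y$ be a non-special cubic fourfold. Then $\Hacm$ is generically smooth along all its irreducible components. These components are exactly the closures of the non-empty loci of surfaces $S$ with a fixed Hilbert function and with $E_S$ of a fixed admissible type. Up to an even shift, every admissible type occurs.
\end{thm}

\noindent\textbf{Applications.}
Cutting the surfaces with hypersurfaces of large degree, we extend the construction of \cite{LLSvS} to every Mukai vector, up to birational equivalence.

\begin{prop}[Proposition \ref{prop:curves}]
Every non-empty moduli space $M_\sigma(v)$ is the MRC quotient of an irreducible component of the Hilbert scheme of smooth connected curves in $Y$.
\end{prop}

We also obtain a description by projective geometry of the K3 surfaces associated to $Y$, for all discriminants at once.

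\begin{prop}[Proposition \ref{prop:K3}]
A projective K3 surface $X$ is the MRC quotient of a component of $\Hacm$ if and only if there is a Fourier--Mukai equivalence $\Ku(Y)\cong\Db(X,\alpha)$ for some Brauer class $\alpha$.
\end{prop}

Theorem \ref{thm:main} holds as well for moduli spaces of stable ACM bundles (Proposition \ref{prop:bundles}). For non-special $Y$, the MRC fibers are closures of liaison classes (Proposition \ref{prop:liaison}), and $\Hacm$ is singular: it has two components which meet, with quotients $F_Y\times F_Y$ and $M_Y$ (Proposition \ref{prop:meet}).

Our descriptions are birational, whereas those of \cite{LPZ1} are biregular. We do not determine which Hilbert functions occur for a given type, and we make no claim about non-ACM surfaces or about arbitrary components of the Hilbert scheme of curves.

\medskip
\noindent\textbf{Related works.}
Holomorphic two-forms on spaces of rational curves in $Y$ were constructed in \cite{dJS}. The Kuznetsov component was used to study particular families of ACM bundles in \cite{LMS} and of twisted cubics in \cite{LLMS}; see \cite{BMS} for a recent survey of the categorical approach. The idea of producing surfaces in $Y$ from stable objects appears in work of Bayer, Bertram, Macr\`i and Perry on certain Hassett divisors, reported in \cite{BM}. The correspondence between subschemes of codimension two and stable classes of modules is classical in liaison theory (see \cite{Rao}).

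Harder--Narasimhan strata have been used to describe irreducible components in other two-dimensional Calabi--Yau settings, such as modules over preprojective algebras \cite{BKT} and sheaves of rank two on K3 surfaces \cite{Miz}. Theorem \ref{thm:classification} is an analogue of Kac's canonical decomposition for quiver representations \cite{Kac}. Its proof uses Mumford's method \cite{Mum}; the relation between objects of $\Ku(Y)$ and one-cycles on $Y$ was studied in \cite{SY}.

\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{sec:prelim} collects the results we use on moduli spaces and Cohen--Macaulay modules. In Section \ref{sec:strata} we parametrize all the surfaces with given Harder--Narasimhan factors by open subsets of vector bundles over affine spaces. This is possible because the Serre functor is $[2]$, and it proves Theorems \ref{thm:main} and \ref{thm:existence} without checking the stability of any particular object. In Section \ref{sec:nonspecial} we prove a vanishing theorem for morphisms between general stable objects and deduce Theorem \ref{thm:classification}. Section \ref{sec:applications} contains the applications.

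\section{Kuznetsov component and Cohen--Macaulay modules}\label{sec:prelim}

We first state the known results on moduli spaces in $\Ku(Y)$. Then we recall Orlov's equivalence and define the objects $E_S$. We work over $\C$; varieties are integral and points are closed. A \emph{family} of objects over a variety $T$ is a perfect complex on $Y\times T$ whose fibers lie in $\Ku(Y)$.

\subsection{Stability conditions and moduli spaces}\label{sec:moduli}

The Serre functor of $\Ku(Y)$ is $[2]$. We write $N(Y)$ for the algebraic Mukai lattice, with the even pairing $(v,w)=-\chi(v,w)$. It contains a copy of $A_2$ with basis $\lambda_1,\lambda_2$, where $\lambda_i^2=2$ and $(\lambda_1,\lambda_2)=-1$.

Let $\Stab^\dagger(\Ku(Y))$ be the component of the stability manifold containing the stability conditions of \cite{BLMS}. The central charge $Z$ identifies it locally with $\Hom(N(Y),\C)$. We call $\sigma\in\Stab^\dagger(\Ku(Y))$ \emph{generic} if $Z(v)$ and $Z(w)$ are linearly independent over $\R$ whenever $v$ and $w$ are linearly independent. This excludes countably many real hypersurfaces. A generic $\sigma$ lies on no wall, and every chamber for every Mukai vector contains generic points.

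Let $\fM_\sigma(v)$ be the stack of semistable objects with Mukai vector $v$ and a fixed phase. It is an algebraic stack of finite type with a good moduli space $M_\sigma(v)$, by \cite[Theorem 21.24]{BLMNPS}.

\begin{thm}[\cite{BLMNPS,LPZ2,Sac}]\label{thm:moduli}
Let $\sigma$ be generic and $v=mv_0$, with $v_0$ primitive and $m\geq1$. Then $\fM_\sigma(v)$ is non-empty if and only if $v_0^2\geq-2$. In this case it is irreducible, and the following hold.
\begin{enumerate}
\item If $v_0^2=-2$, its only object is $G^{\oplus m}$, where $G$ is stable and rigid.
\item If $v_0^2=0$, then $X=M_\sigma(v_0)$ is a K3 surface with $H^2(X,\Z)\cong v_0^\perp/\Z v_0$, the twisted universal family gives an equivalence $\Db(X,\alpha)\cong\Ku(Y)$, and $M_\sigma(v)\cong\Sym^mX$.
\item If $v_0^2>0$, then $M_\sigma(v)$ is a projective variety of dimension $v^2+2$ with symplectic singularities, and its general point is stable. If $m=1$, it is a hyperk\"ahler manifold, and its symplectic form is the image of a generator of $H^{3,1}(Y)$ under the Mukai homomorphism.
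\end{enumerate}
\end{thm}

\begin{proof}
The primitive case is \cite[Theorem 29.2]{BLMNPS}. It implies the criterion for non-emptiness and (1), since stable objects have $v^2\geq-2$. For the equivalence in (2), see \cite[Section 33]{BLMNPS}. It identifies $\fM_\sigma(v)$ with the irreducible stack of twisted sheaves of length $m$ on $X$.

In (3), the statements on $M_\sigma(v)$ for $m>1$ are the main results of \cite{LPZ2} (for $m=2$ and $v_0^2=2$) and of \cite{Sac}. It remains to see that stable objects are dense in the stack. Near a polystable object, $\fM_\sigma(v)$ is modeled on the zero fiber of the moment map of the Ext-quiver (see \cite{CPZ,Dav}). For every partition $m=m_1+\dots+m_k$ with $k\geq2$ we have $m^2v_0^2+2>\sum_i(m_i^2v_0^2+2)$. So this fiber is irreducible and its general point is simple, by \cite[Theorem 1.2]{CB}.
\end{proof}

In all cases $M_\sigma(v)$ has canonical singularities and trivial canonical class, so it is not uniruled. We call an object of $\fM_\sigma(v)$ \emph{good} if we are in case (1), or in case (2) and it is a sum of pairwise non-isomorphic stable objects, or in case (3) and it is stable. The good objects form the preimage of a dense open subset of $M_\sigma(v)$. A good object $G$ is determined up to isomorphism by its point in $M_\sigma(v)$, and
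\begin{equation}\label{eq:good}
\ext^1(G,G)=\dim M_\sigma(v).
\end{equation}

\subsection{Surfaces and objects}\label{sec:objects}

Let $R$ be the homogeneous coordinate ring of $Y$, a Gorenstein ring of dimension $5$. All $R$-modules are graded and finitely generated, and $\Hom$ and $\Ext$ between them denote the parts of degree zero. A module is \emph{maximal Cohen--Macaulay (MCM)} if it is zero or has depth $5$; the associated sheaf on $Y$ is then locally free.

Let $\Dsg(R)$ be the quotient of the bounded derived category of $R$-modules by the perfect complexes. We use three facts from \cite{Buc,Eis}.
\begin{enumerate}
\item[(i)] Two MCM modules are isomorphic in $\Dsg(R)$ if and only if they become isomorphic after adding free modules.
\item[(ii)] If $M$ is MCM and $N$ is any module, then $\Ext^1(M,N)=\Hom_{\Dsg(R)}(M,N[1])$.
\item[(iii)] We have $M[2]\cong M(3)$ in $\Dsg(R)$.
\end{enumerate}
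By Serre duality, $\Ku(Y)$ is the left orthogonal of $\OO_Y(-3)$, $\OO_Y(-2)$, $\OO_Y(-1)$. Hence Orlov's theorem \cite{Orl} says that
\[\Psi:\Ku(Y)\to\Dsg(R),\qquad \Psi(E)=\bigoplus_{j\geq1}R\Gamma(Y,E(j)),\]
is an equivalence.

\begin{defn}
For an ACM surface $S\subset Y$ with saturated ideal $I_S\subset R$, we set $E_S=\Psi^{-1}(I_S)$. By the \emph{Hilbert function} of $S$ we mean that of $I_S$.
\end{defn}

The module $I_S$ has depth $4$. Its MCM approximation (see \cite{AB}) is therefore an exact sequence
\begin{equation}\label{eq:approx}
0\to F\to M\to I_S\to0
\end{equation}
with $F$ free and $M$ MCM. In particular, $M\cong\Psi(E_S)$ in $\Dsg(R)$.

\section{Harder--Narasimhan strata of the Hilbert scheme}\label{sec:strata}

In this section we prove Theorems \ref{thm:main} and \ref{thm:existence}. We start by showing how a family of objects gives rise to families of surfaces. We apply this to a family containing all objects with prescribed Harder--Narasimhan factors. The last step is a bound for the tangent space, which detects strata that are components.

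\subsection{From objects to surfaces}

Fix an affine variety $T=\operatorname{Spec}A$ and a family $\EE$ over $T$.

\begin{lem}\label{lem:modules}
There is a finitely generated graded $(R\otimes A)$-module $\MM$, flat over $A$, such that for all $t\in T$ the fiber $\MM_t$ is MCM and isomorphic to $\Psi(\EE_t)$ in $\Dsg(R)$.
\end{lem}

\begin{proof}
Represent $\EE$ by a bounded complex of vector bundles. The \v Cech complex $C$ computing $\bigoplus_{j\geq1}R\Gamma(Y\times T,\EE(j))$ is a bounded complex of $A$-flat graded $(R\otimes A)$-modules with finitely generated cohomology, and its fiber at $t$ is $\Psi(\EE_t)$. Choose a bounded above resolution $L\to C$ by finitely generated graded free modules. There is an integer $n_0$ such that $L\otimes_AN$ is exact in degrees $\leq-n_0$ for every $A$-module $N$.

Take an even integer $n\geq n_0+5$ and set $\NN=\coker(L^{-n-1}\to L^{-n})$. The truncation $L^{\leq-n}$ is a free resolution of $\NN$ which remains exact after tensoring with any $A$-module. So $\NN$ is flat over $A$. Each $\NN_t$ is a fifth syzygy, hence MCM, and the map $L_t\to\NN_t[n]$ has perfect cone. By (iii), we can take $\MM=\NN(3n/2)$.
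\end{proof}

Let $h$ be the Hilbert function of some ACM surface. The Hilbert function of $\MM_t$ does not depend on $t$. An \emph{$h$-pair} is a pair $(F,F')$ of free $R$-modules such that the Hilbert functions satisfy $h_{\MM_t}+h_{F'}-h_F=h$. The spaces $\Hom(F,\MM_t\oplus F')$ form a vector bundle over $T$. Let $P(F,F')$ be the open subset of this bundle consisting of the points $(t,\varphi)$ such that the induced map of vector bundles on $Y$ is injective on fibers outside a subset of codimension at least two. If it is non-empty, then $P(F,F')$ is irreducible and dominates $T$.

\begin{prop}\label{prop:param}
There are morphisms $\rho:P(F,F')\to\Hacm$ with the following properties.
\begin{enumerate}
\item The surface $S=\rho(t,\varphi)$ satisfies $I_S\cong\coker\varphi$. It has Hilbert function $h$, and $E_S\cong\EE_t$.
\item Every ACM surface $S$ with Hilbert function $h$ and $E_S\cong\EE_t$ is of the form $\rho(t,\varphi)$, for some $h$-pair and some $\varphi$.
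\item Given two $h$-pairs, there is a third one for which $\rho(P(F,F')_t)$ contains the corresponding sets for the first two, for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(t,\varphi)\in P(F,F')$ and $Q=\coker\varphi$. As $\varphi$ is injective, $Q$ has Hilbert function $h$ and depth at least $4$. The sheaf $\widetilde Q$ has projective dimension at most one and is locally free in codimension one, so it is torsion free. Its Hilbert polynomial shows that it has rank one and $c_1=0$. Hence $\widetilde Q\cong\II_S$ for a subscheme $S$ of dimension two. The bound on the depth gives $Q\cong I_S$, and then $R/I_S$ has depth at least $3$. So $S$ is ACM, and $I_S\cong\MM_t$ in $\Dsg(R)$.

The cokernel of the universal map is flat over $P(F,F')$, and the maximal minors map it to its determinant. This determinant is trivial on the fibers, so it is pulled back from $P(F,F')$. The map is injective on each fiber. It therefore defines a flat family of subschemes, hence a morphism $\rho$ satisfying (1).

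For (2), take a sequence $0\to F_0\to M\to I_S\to0$ as in \eqref{eq:approx}. By (i), there are free modules $F_1,F'$ with $M\oplus F_1\cong\MM_t\oplus F'$. Then $I_S$ is the cokernel of an injective map $F_0\oplus F_1\to\MM_t\oplus F'$, which degenerates only along $S$.

For (3), let $(F_1,F_1')$ and $(F_2,F_2')$ be $h$-pairs. The free modules $F_1\oplus F_2'$ and $F_2\oplus F_1'$ have the same Hilbert function, so they are isomorphic. Adding an identity map to $\varphi$ does not change its cokernel. Thus the pair $(F_1\oplus F_2',F_1'\oplus F_2')$ works.
\end{proof}

\subsection{Families of extensions}

The next lemma is the place where the Serre functor enters. In a filtration with factors $G_1,\dots,G_r$, the object $G_1$ is the first subobject.

\begin{lem}\label{lem:extensions}
Let $\GG_1,\dots,\GG_r$ be families over an affine variety $T_0$. Assume that, for all $t$ and all $i<j$, every Harder--Narasimhan phase of $\GG_{i,t}$ is greater than every such phase of $\GG_{j,t}$. Then there is a family $\EE$ over $T=T_0\times\A^n$, for some $n$, which is an iterated extension of the $\GG_i$, and such that every object having a filtration with factors $\GG_{1,t},\dots,\GG_{r,t}$ is isomorphic to $\EE_{(t,a)}$ for some $a\in\A^n$.
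\end{lem}

\begin{proof}
By induction we have such a family $\EE'$ over $T'=T_0\times\A^{n'}$ for the first $r-1$ factors. For $s\in T'$ and $k\geq2$, Serre duality and the assumption on the phases give
\[\Ext^k(\GG_{r,s},\EE'_s)=\Hom(\EE'_s,\GG_{r,s}[2-k])^\vee=0.\]
So the perfect complex $K=R\Hom_{Y\times T'}(\GG_r,\EE')$ of $\OO(T')$-modules lies in degrees at most one, and $H^1(K)\otimes\C(s)=\Ext^1(\GG_{r,s},\EE'_s)$ for every $s$. Choose generators $e_1,\dots,e_l$ of $H^1(K)$. Over $T'\times\A^l$, the extension of $\GG_r$ by $\EE'$ with class $\sum a_ie_i$ has the required property.
\end{proof}

\subsection{The strata and their MRC quotients}

Let $\gamma=(v_i,\phi_i)_{i=1}^r$ be a type; the zero object has the empty type. Let $\Sigma(\gamma,h)$ be the set of ACM surfaces $S$ with Hilbert function $h$ and $E_S$ of type $\gamma$, and let $\HH(\gamma,h)$ be its closure in $\Hacm$. Taking the Harder--Narasimhan factors gives a map of sets
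\[\pi:\Sigma(\gamma,h)\to B_\gamma:=M_\sigma(v_1)\times\dots\times M_\sigma(v_r).\]

A \emph{chart} for $\gamma$ is an affine variety $T_0$ with a dominant morphism to $\prod_i\fM_\sigma(v_i)$. As this stack is irreducible, each of its points is in the image of a chart: take an affine open subset of an irreducible component of a smooth atlas. Given a chart, Lemma \ref{lem:extensions} provides a family over $T=T_0\times\A^n$, to which we apply Proposition \ref{prop:param}. We get morphisms
\[\rho:P(F,F')\to\Hacm,\qquad \tau:P(F,F')\to T\to T_0\to B_\gamma.\]
The image of $\rho$ is contained in $\Sigma(\gamma,h)$, and $\pi\circ\rho=\tau$. Moreover, $\tau$ is dominant whenever $P(F,F')$ is non-empty.

\begin{prop}\label{prop:strata}
Assume that $\Sigma(\gamma,h)$ is non-empty.
\begin{enumerate}
\item The closed set $\HH(\gamma,h)$ is irreducible. For every chart, it is dominated by one of the varieties $P(F,F')$.
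\item The set $\Sigma(\gamma,h)$ contains a dense open subset of $\HH(\gamma,h)$ on which $\pi$ is a dominant morphism with unirational general fiber.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:param}(2), every point of $\Sigma(\gamma,h)$ lies in $\rho(P(F,F'))$ for some chart and some $h$-pair. As $P(F,F')$ is irreducible and $\tau$ is dominant, $\pi^{-1}(U)$ is dense in $\Sigma(\gamma,h)$ for every dense open subset $U\subset B_\gamma$.

Now fix a chart. Choose $U$ contained in its image and parametrizing tuples of good objects. A point of $U$ determines the factors up to isomorphism, so
\[\pi^{-1}(U)\subset\bigcup_{(F,F')}\rho(P(F,F'))\subset\Sigma(\gamma,h).\]
By Proposition \ref{prop:param}(3), this is a directed union of irreducible constructible sets. A member $\rho(P)$ of maximal dimension is dense in the union, hence in $\HH(\gamma,h)$. This proves (1).

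The image of $(\rho,\tau):P\to\HH(\gamma,h)\times B_\gamma$ is an irreducible constructible set, which projects injectively and dominantly to the first factor. In characteristic zero such a projection is birational. So $\pi$ is a dominant morphism on a dense open subset $\HH^\circ$ of $\HH(\gamma,h)$ contained in $\rho(P)$.

Finally, let $b\in U$ be the image of $t\in T_0$. The set $\pi^{-1}(b)$ is the directed union of the images of the parts of the $P(F,F')$ lying over $\{t\}\times\A^n$. These parts are open subsets of vector bundles over $\A^n$. As before, one of them dominates the closure of $\pi^{-1}(b)$, which is therefore irreducible and unirational if it is non-empty. For general $b$, the fiber $\HH^\circ\cap\pi^{-1}(b)$ is non-empty and open in $\pi^{-1}(b)$, so it has the same closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are countably many pairs $(\gamma,h)$, and the closed sets $\HH(\gamma,h)$ cover $\Hacm$. Since $\C$ is uncountable, $\HH$ is contained in one of them. By Proposition \ref{prop:strata}(1), we have $\HH=\HH(\gamma,h)$. By Proposition \ref{prop:strata}(2), the general $E_S$ has type $\gamma$, and $\pi:\HH\dashrightarrow B_\gamma$ is dominant with unirational general fiber. As $B_\gamma$ is not uniruled, $\pi$ is the MRC fibration of a smooth projective model of $\HH$.
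\end{proof}

\subsection{Tangent spaces and existence of components}

For an ACM surface $S$, let $\LL(S)$ be the closure of the set of ACM surfaces $S'$ with the same Hilbert function and with $E_{S'}\cong E_S$.

\begin{lem}\label{lem:tangent}
We have $\dim T_S\Hilb(Y)\leq\dim\LL(S)+\ext^1(E_S,E_S)$.
\end{lem}

\begin{proof}
Write $I=I_S$. Since $R/I$ has depth at least two, the tangent space is $\Hom(I,R/I)$. It injects into $\Ext^1(I,I)$, because $\Hom(I,I)=\Hom(I,R)=\C$. Up to sign, this injection sends a first order deformation of the ideal to its class as a self-extension of $I$. From \eqref{eq:approx} and (ii) we get an exact sequence
\[\Hom(F,I)\xrightarrow{\ \partial\ }\Ext^1(I,I)\to\Ext^1(M,I)\cong\Ext^1(E_S,E_S).\]
So it is enough to show that $\partial$ has rank at most $\dim\LL(S)$.

Apply Proposition \ref{prop:param} with $T$ a point and $\MM=M$. We get a morphism $\rho$ to $\LL(S)$ from a neighborhood of the given map $\varphi$ in $\Hom(F,M)$. For $\psi\in\Hom(F,M)$, the self-extension $\coker(\varphi+\epsilon\psi)$ of $I$ is the pushout of \eqref{eq:approx} along the composition of $-\psi$ with $M\to I$. The map $\Hom(F,M)\to\Hom(F,I)$ is surjective. Hence the rank of $\partial$ is the rank of the differential of $\rho$ at $\varphi$, which is at most the dimension of the image of $\rho$.
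\end{proof}

\begin{cor}\label{cor:criterion}
Assume that $\ext^1(E_S,E_S)\leq\dim B_\gamma$ for general $S\in\HH(\gamma,h)$. Then $\HH(\gamma,h)$ is an irreducible component of $\Hacm$. For general $S$ in it, the Hilbert scheme is smooth at $S$, and $\LL(S)$ is the closure of the fiber of $\pi$ through $S$.
\end{cor}

\begin{proof}
For general $S$, the closure of this fiber is irreducible of dimension $\dim\HH(\gamma,h)-\dim B_\gamma$, and it contains $\LL(S)$. By Lemma \ref{lem:tangent},
\[\dim T_S\Hilb(Y)\leq\dim\LL(S)+\dim B_\gamma\leq\dim\HH(\gamma,h).\]
Both inequalities must be equalities, and the claims follow.
\end{proof}

\begin{lem}\label{lem:bourbaki}
For every non-zero $E\in\Ku(Y)$ there are a smooth connected ACM surface $S$ and an integer $n$ such that $E_S\cong E[2n]$.
\end{lem}

\begin{proof}
Represent $\Psi(E)$ by an MCM module $M$ of rank $s\geq2$, and choose $k$ such that $\widetilde M(k)$ is globally generated. Set $F=R(-k)^{s-2}\oplus R(-k-j)$, where $j\in\{0,1,2\}$ is such that the integer $c=c_1(\widetilde M)-c_1(\widetilde F)$ is divisible by $3$. By Bertini's theorem for degeneracy loci, a general $\varphi:F\to M$ drops rank along a subscheme $S$ which is empty or smooth of codimension two; the locus of corank two has expected codimension six and is empty. As in Proposition \ref{prop:param}, we have $\coker\varphi\cong I_S(c)$, and this module has depth at least $4$. By (iii), $I_S\cong M[-2c/3]$ in $\Dsg(R)$. This is non-zero, so $S$ is non-empty. Thus $S$ is an ACM surface, and in particular it is connected.
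\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Choose semistable objects with Mukai vectors $v_1,\dots,v_r$. After even shifts, we may assume that their phases satisfy $\phi_i-\phi_{i+1}>1$. By Lemma \ref{lem:bourbaki}, after a further common even shift their direct sum is $E_{S_0}$ for a smooth connected ACM surface $S_0$. Let $\gamma$ be its type and $h$ its Hilbert function.

Let $G_1,\dots,G_r$ be the factors of $E_S$, for $S$ general in $\HH(\gamma,h)$. They are good by Proposition \ref{prop:strata}. The groups $\Ext^1(G_i,G_j)$ vanish for $i<j$ by the choice of the phases, and for $i>j$ by Serre duality. So $E_S=\bigoplus_iG_i$, and \eqref{eq:good} gives $\ext^1(E_S,E_S)=\dim B_\gamma$. By Corollary \ref{cor:criterion}, $\HH(\gamma,h)$ is a component along which the Hilbert scheme is generically smooth. It contains $S_0$, so its general member is smooth and connected. Its MRC quotient is $B_\gamma$ by Theorem \ref{thm:main}.
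\end{proof}

\section{Components for non-special cubic fourfolds}\label{sec:nonspecial}

In this section we prove Theorem \ref{thm:classification}. We assume that $Y$ is non-special, so that $N(Y)=A_2$. Let $\sigma$ be a translate of a stability condition of \cite{BLMS} under the action of $\widetilde{\mathrm{GL}}{}_2^+(\R)$, chosen so that $|Z(v)|^2=v^2$. It is generic. Writing $|v|=\sqrt{v^2}$, semistable objects with Mukai vectors $v,w$ and phases $\phi,\psi$ satisfy
\begin{equation}\label{eq:cos}
(v,w)=|v|\,|w|\cos\pi(\psi-\phi).
\end{equation}
Every non-zero class has $v^2\geq2$, so we are always in case (3) of Theorem \ref{thm:moduli}.

\subsection{Morphisms between general stable objects}

Let $\EE$ be a family over a smooth variety $U$. The component of $\ch_3(\EE)$ in $H^0(U,\Omega_U^2)\otimes H^3(Y,\Omega^1_Y)$ defines a two-form $\omega_\EE$ on $U$, once a generator of the line $H^3(Y,\Omega_Y^1)$ is fixed. This construction is additive and commutes with pullback. If $v$ is primitive and $U\to M_\sigma(v)$ is \'etale, then $\omega_\EE$ is non-degenerate, by Theorem \ref{thm:moduli}(3).

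Suppose that a sum of families has $\ch_3=0$ in $\CH^3(Y)_\Q$ at every point of $U$. By the argument of Bloch and Srinivas \cite{BS}, its $\ch_3$ vanishes over a dense open subset of $U$. Hence the sum of the associated two-forms is zero.

\begin{thm}\label{thm:vanishing}
Let $(E,F)$ be a general pair of stable objects with given Mukai vectors $v,w$ and given phases $\phi,\psi$. If $0<\psi-\phi\leq\frac12$, then $\Hom(E,F)=0$.
\end{thm}

\begin{proof}
Since the stacks $\fM_\sigma$ are irreducible, by semicontinuity it is enough to find one semistable pair with $\Hom(E,F)=0$. Taking direct sums, we may assume that $v$ and $w$ are primitive. Suppose that every pair $(E,F)$ has a non-zero morphism $f:E\to F$. Consider the triangle
\[E\xrightarrow{f}F\to G\to E[1].\]
Let $G_1,\dots,G_k$ be the stable factors of the Harder--Narasimhan factors of $G$, and let $g_1,\dots,g_k$ be their Mukai vectors. We claim that
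\begin{equation}\label{eq:drop}
\sum_{j=1}^k(g_j^2+2)<(v^2+2)+(w^2+2).
\end{equation}

The phases of $G$ lie in the interval $[\psi,\phi+1]$, which has length less than one. So $g_j=b_jw-a_jv$ with $a_j,b_j\geq0$ and $\sum a_j=\sum b_j=1$. Consider the vectors $u_j=(a_j|v|,b_j|w|)$ in the first quadrant of the Euclidean plane. Their sum is $(|v|,|w|)$. Since $(v,w)\geq0$ by \eqref{eq:cos}, we have $|u_j|^2\geq g_j^2\geq2$. Projecting the unit vectors $\hat u_j=u_j/|u_j|$ to the diagonal shows that $|\sum\hat u_j|^2\geq k^2/2$. Therefore
\[v^2+w^2-\sum_jg_j^2\ \geq\ \sum_{i\neq j}u_i\cdot u_j\ \geq\ 2\sum_{i\neq j}\hat u_i\cdot\hat u_j\ \geq\ k^2-2k.\]
This gives
\[\sum_j(g_j^2+2)\leq v^2+w^2+4-(k-2)^2.\]
So \eqref{eq:drop} can fail only if $k=2$ and $u_1\cdot u_2=0$, that is, if $\{g_1,g_2\}=\{-v,w\}$. In that case the last Harder--Narasimhan factor of $G$ is a stable object $F'$ of phase $\psi$. As $\Hom(E[1],F')=0$, the composition $F\to G\to F'$ is non-zero, hence an isomorphism. Then $F\to G$ splits and $f=0$, a contradiction. This proves \eqref{eq:drop}.

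For each Mukai vector, cover the moduli space of stable objects by finitely many smooth varieties, \'etale over it and carrying universal families. Fix such varieties $U$ for $v$ and $V$ for $w$, with families $\EE$ and $\FF$. For classes $g_j$ satisfying \eqref{eq:drop}, and such varieties $U_j$ with families $\GG_j$, the relation
\[\ch_3(F)-\ch_3(E)=\sum_j\ch_3(G_j)\quad\text{in }\CH^3(Y)_\Q\]
defines a countable union of closed subsets of $U\times V\times\prod_jU_j$. We have shown that, as the $g_j$ and the $U_j$ vary, these sets cover $U\times V$. So an irreducible component of one of them dominates $U\times V$. On its smooth locus we have
\[\omega_\FF-\omega_\EE=\sum_j\omega_{\GG_j}.\]
The left hand side has generic rank $(v^2+2)+(w^2+2)$. The right hand side has rank at most $\sum_j\dim U_j=\sum_j(g_j^2+2)$. This contradicts \eqref{eq:drop}.
\end{proof}

We can now describe the general object of a stratum. If $E$ has Harder--Narasimhan factors $G_1,\dots,G_r$, we write $e_i\in\Ext^1(G_{i+1},G_i)$ for the class of the subquotient of $E$ with factors $G_i$ and $G_{i+1}$.

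\begin{lem}\label{lem:general}
For general $S\in\HH(\gamma,h)$, the factors $G_i$ of $E_S$ are stable and have the following properties.
\begin{enumerate}
\item If $\phi_i-\phi_j\geq\frac12$, then $\Ext^1(G_i,G_j)=\Ext^1(G_j,G_i)=0$.
\item If $\phi_i-\phi_{i+1}<\frac12$, then $\Hom(G_{i+1},G_i)=0$, the space $\Ext^1(G_{i+1},G_i)$ has dimension $(v_i,v_{i+1})>0$, and $e_i\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:strata}(1), it is enough to check this at a general point of $T=T_0\times\A^n$, where $T_0$ is a chart. There the factors form a general tuple of stable objects.

In (1) the two groups are dual, and the first is $\Hom(G_i,G_j[1])$. It vanishes by stability if $\phi_i-\phi_j>1$. It vanishes if $\phi_i-\phi_j=1$, because the moduli spaces have positive dimension and so $G_i\not\cong G_j[1]$. In the remaining cases it vanishes by Theorem \ref{thm:vanishing}.

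In (2), Theorem \ref{thm:vanishing}, stability and Serre duality show that $\Ext^k(G_{i+1},G_i)=0$ for $k\neq1$. This gives the dimension, which is positive by \eqref{eq:cos}. Over the open subset of $T$ where this vanishing holds, $e_i$ is a section of a vector bundle. It is not the zero section, since by Lemma \ref{lem:extensions} the family contains the direct sum of a non-split extension of $G_{i+1}$ by $G_i$ with the other factors.
\end{proof}

\subsection{Admissible types}

\begin{prop}\label{prop:admissible}
If $\gamma$ is admissible, then $\ext^1(E_S,E_S)\leq\dim B_\gamma$ for general $S\in\HH(\gamma,h)$.
\end{prop}

\begin{proof}
Let $J$ be the set of indices $i$ with $\phi_i-\phi_{i+1}<\frac12$. For $i\in J$ we have $(v_i,v_{i+1})=1$ and $|v_i|\,|v_{i+1}|\geq2$, so $\phi_i-\phi_{i+1}\geq\frac13$ by \eqref{eq:cos}. Hence non-consecutive phases differ by at least $\frac23$.

Consider the spectral sequence of the Harder--Narasimhan filtration,
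\[E_1^{p,q}=\bigoplus_{j-i=p}\Ext^{p+q}(G_j,G_i)\ \Longrightarrow\ \Ext^{p+q}(E_S,E_S),\]
in which $d_1$ is the graded commutator with $\sum e_i$. By Lemma \ref{lem:general}, the only terms of total degree one are
\begin{gather*}
E_1^{0,1}=\bigoplus_i\Ext^1(G_i,G_i),\\
E_1^{1,0}=\bigoplus_{i\in J}\C e_i,\qquad E_1^{-1,2}=\bigoplus_{i\in J}\C e_i^\vee,
\end{gather*}
where $e_i^\vee\in\Ext^1(G_i,G_{i+1})$ is Serre dual to $e_i$.

The differential $E_1^{0,0}=\C^r\to E_1^{1,0}$ sends $(c_i)$ to $\sum_{i\in J}\pm(c_i-c_{i+1})e_i$, so it is surjective. The differential $E_1^{-1,2}\to E_1^{0,2}=\C^r$ sends $e_i^\vee$ to a vector whose non-zero entries are exactly those in positions $i$ and $i+1$, so it is injective. Only a subquotient of $E_1^{0,1}$ survives, and this space has dimension $\dim B_\gamma$ by \eqref{eq:good}.
\end{proof}

\subsection{Non-admissible types}

\begin{prop}\label{prop:nonadmissible}
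If $\gamma$ is not admissible, then $\HH(\gamma,h)$ is not an irreducible component of $\Hacm$.
\end{prop}

\begin{proof}
Assume that it is a component, and let $S$ be a general point of it. By Proposition \ref{prop:strata}(2), the set $\Sigma(\gamma,h)$ contains a neighborhood of $S$ in the Hilbert scheme. Consider any family over an affine variety $T$ which contains $E_S$. By Proposition \ref{prop:param}, some $P(F,F')$ dominates $T$ and has $S$ in its image. It follows that the general member of the family has type $\gamma$. We will construct a family for which this fails.

There is an index $i$ with $\phi_i-\phi_{i+1}<\frac12$ and $l:=(v_i,v_{i+1})\geq2$. Let $B$ be the subquotient of $E_S$ with factors $G_i$ and $G_{i+1}$, and let $\gamma'$ be its type. By Lemma \ref{lem:general}(2), $B$ is a non-split extension of two stable objects with no morphisms between them. So $B$ is simple, and it has no negative self-extensions. The moduli space $\Spl$ of objects with these two properties and Mukai vector $v_i+v_{i+1}$ is a smooth algebraic space by \cite[Theorem 31.1]{BLMNPS}, and
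\[\dim\Spl=v_i^2+v_{i+1}^2+2l+2.\]

Let $W\subset\Spl$ be the set of objects of type $\gamma'$ whose factors $G_i',G_{i+1}'$ are stable and satisfy $\Hom(G'_{i+1},G_i')=0$. It is the image of a $\P^{l-1}$-bundle over an \'etale cover of an open subset of $M_\sigma(v_i)\times M_\sigma(v_{i+1})$. Hence
\[\dim W\leq v_i^2+v_{i+1}^2+l+3<\dim\Spl.\]
By Lemma \ref{lem:extensions}, applied to a chart for $\gamma'$, every point of $\Spl$ of type $\gamma'$ lies in an irreducible family whose general member is in $W$. So these points lie in the closure of $W$. Consequently, there is a family $\BB$ over an affine variety $U$, \'etale over $\Spl$, which contains $B$ and whose general member is not of type $\gamma'$.

The largest and the smallest phase are semicontinuous in families (see \cite[Section 20]{BLMNPS}). After shrinking $U$ around $B$, all the phases of all $\BB_u$ therefore lie in $[\phi_{i+1},\phi_i]$. Apply Lemma \ref{lem:extensions} to
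\[G_1,\dots,G_{i-1},\ \BB,\ G_{i+2},\dots,G_r\]
over $U$. The resulting family contains $E_S$. The Harder--Narasimhan factors of a member lying over $u$ are those of $\BB_u$, together with the $G_j$ for $j\neq i,i+1$. So the general member is not of type $\gamma$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Every component is of the form $\HH(\gamma,h)$, by the proof of Theorem \ref{thm:main}, and $\gamma$ is admissible by Proposition \ref{prop:nonadmissible}. Conversely, if $\gamma$ is admissible and $\Sigma(\gamma,h)$ is non-empty, Proposition \ref{prop:admissible} and Corollary \ref{cor:criterion} show that $\HH(\gamma,h)$ is a component along which the Hilbert scheme is generically smooth. Every non-empty type is the type of a direct sum of semistable objects, so it occurs up to an even shift by Lemma \ref{lem:bourbaki}. The empty type is given by complete intersections.
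\end{proof}

\section{Applications}\label{sec:applications}

We now turn to curves, K3 surfaces and vector bundles, for an arbitrary smooth cubic fourfold $Y$. The last two subsections concern non-special cubic fourfolds.

\subsection{Hilbert schemes of curves}

\begin{prop}\label{prop:curves}
Every finite product of non-empty moduli spaces $M_\sigma(v_i)$ is the MRC quotient of an irreducible component of the Hilbert scheme of smooth connected curves in $Y$.
\end{prop}

\begin{proof}
Take a component $\HH$ as in Theorem \ref{thm:existence}. Let $\HH^\circ\subset\HH$ be a dense subset, open in $\Hacm$, of smooth connected surfaces with constant Hilbert function. Let $p$ be their Hilbert polynomial. Choose $k\geq3$ at least equal to the Gotzmann number of $p$, and $m>k+1$.

Let $\mathcal P\to\HH^\circ$ be the projective bundle with fibers $\P((R/I_S)_m)$. A point $(S,g)$ of $\mathcal P$ defines an ACM curve $C$ with $I_C=I_S+(g)$, which is smooth and connected for general $g$. The ideals of $C$ and $S$ agree in degrees at most $k+1$. So $C$ determines $S$, and the morphism $\mathcal P\to\Hilb(Y)$ is injective.

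We claim that its image contains a neighborhood of $C$. The curves $C'$ near $C$ are ACM with the same Hilbert function. The parts of degree $k$ and $k+1$ of their ideals in $\P^5$ thus form vector bundles, of codimension $p(k)$ and $p(k+1)$. By Gotzmann's description of the Hilbert scheme \cite{Got}, they define a flat family of subschemes $S'$ with Hilbert polynomial $p$, and $C'\subset S'\subset Y$. For $C'$ near $C$ we have $S'\in\HH^\circ$. Comparing Hilbert functions, we find a form $g'$ of degree $m$ which vanishes on $C'$ and not on $S'$. Then $C'$ is contained in $S'\cap\{g'=0\}$ and has the same Hilbert polynomial, so they are equal.

The closure of the image of $\mathcal P$ is therefore an irreducible component. It is birational to $\mathcal P$, and so it has the same MRC quotient as $\HH$.
\end{proof}

\subsection{Associated K3 surfaces}

\begin{prop}\label{prop:K3}
A projective K3 surface $X$ is the MRC quotient of a component of $\Hacm$ if and only if there is a Fourier--Mukai equivalence $\Ku(Y)\cong\Db(X,\alpha)$ for some $\alpha\in\operatorname{Br}(X)$.
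\end{prop}

\begin{proof}
By Theorems \ref{thm:main} and \ref{thm:moduli}, a two-dimensional MRC quotient is birational to a K3 surface $M_\sigma(v)$ with $v$ primitive and isotropic. Birational K3 surfaces are isomorphic, so Theorem \ref{thm:moduli}(2) gives the equivalence.

Conversely, an equivalence induces a Hodge isometry of Mukai lattices (see \cite{Huy}). Let $v$ correspond to the class of a point of $X$. Then there are Hodge isometries
\[H^2(M_\sigma(v),\Z)\cong v^\perp/\Z v\cong H^2(X,\Z).\]
By the Torelli theorem $X\cong M_\sigma(v)$, and Theorem \ref{thm:existence} applies.
\end{proof}

\subsection{Moduli spaces of ACM bundles}

A vector bundle $\mathcal V$ on $Y$ is ACM if $\Gamma_*(\mathcal V)=\bigoplus_jH^0(Y,\mathcal V(j))$ is an MCM module. This is an open condition, satisfied for example by Ulrich bundles.

\begin{prop}\label{prop:bundles}
The MRC quotient of every irreducible component of the moduli space of Gieseker stable ACM bundles on $Y$ is a product of moduli spaces $M_\sigma(v_i)$, and the general fiber of the MRC fibration is unirational.
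\end{prop}

\begin{proof}
Attach to $\mathcal V$ the object $\Psi^{-1}(\Gamma_*(\mathcal V))$ and the Hilbert function $h$ of $\Gamma_*(\mathcal V)$. For an $h$-pair, redefine $P(F,F')$ as the open set where $\varphi$ induces a subbundle with stable ACM quotient $\mathcal V$. It maps to the moduli space, and $\coker\varphi=\Gamma_*(\mathcal V)$ since this cokernel has depth at least $4$.

The three properties of Proposition \ref{prop:param} continue to hold. Indeed, (1) is clear and (3) has the same proof. For (2), fact (i) gives an isomorphism $\Gamma_*(\mathcal V)\oplus F\cong\MM_t\oplus F'$, and we let $\varphi$ be the inclusion of $F$. The proofs of Proposition \ref{prop:strata} and Theorem \ref{thm:main} use nothing else about the Hilbert scheme.
\end{proof}

\subsection{Liaison}

For non-special $Y$, the fibers of the MRC fibration can be described without derived categories.

\begin{prop}\label{prop:liaison}
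Let $Y$ be non-special and let $S$ be a general point of a component $\HH$ of $\Hacm$. Then the surfaces evenly linked to $S$ by complete intersections in $Y$ are dense in the fiber through $S$ of the MRC fibration of $\HH$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:classification}, Proposition \ref{prop:admissible} and Corollary \ref{cor:criterion}, the closure of the fiber is $\LL(S)$. If $E_{S'}\cong E_S$, the MCM modules in the sequences \eqref{eq:approx} for $S$ and $S'$ agree up to free summands. By Rao's theorem \cite{Rao}, the surfaces $S$ and $S'$ are then evenly linked.
\end{proof}

\subsection{The Fano variety and the LLSvS eightfold}

The second alternative in \eqref{eq:admissible} shows that the smoothness in Ellingsrud's theorem does not extend to cubic fourfolds. The first example involves the two varieties studied in \cite{LPZ1}.

\begin{prop}\label{prop:meet}
Let $Y$ be non-special. There is a smooth ACM surface in $Y$ which lies on two irreducible components of $\Hacm$, with MRC quotients $F_Y\times F_Y$ and $M_Y$.
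\end{prop}

\begin{proof}
The roots $\lambda_1$ and $\lambda_1+\lambda_2$ form a basis of $A_2$ and have pairing $1$. Call them $v_1,v_2$, in the order for which we can take $\phi_1=\phi_2+\frac13$. Both moduli spaces $M_\sigma(v_i)$ are isomorphic to $F_Y$, and $M_\sigma(2\lambda_1+\lambda_2)\cong M_Y$ (see \cite[Appendix A]{BLMS} and \cite[Theorems 1.1 and 1.2]{LPZ1}).

Let $G_1,G_2$ be general stable objects with these classes and phases. After a common even shift, Lemma \ref{lem:bourbaki} gives a smooth surface $S$ with $E_S\cong G_1\oplus G_2$. Its type is admissible, so $S$ lies on a component with quotient $F_Y\times F_Y$.

We have $\Ext^1(G_1,G_2)\neq0$, because $\chi(G_1,G_2)=-1$ and both objects lie in a common heart. We claim that a non-split extension $G_2\to B\to G_1$ is stable. Its stable factors have classes in $\Z_{\geq0}v_1+\Z_{\geq0}v_2$. So if $B$ were not stable, it would have a stable subobject of class $v_1$. This has no non-zero morphism to $G_2$, hence it would map isomorphically to $G_1$ and split the extension.

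Scaling the extension class gives a family over $\A^1$ with special member $E_S$ and all other members isomorphic to $B$. By Proposition \ref{prop:param}, $S$ is a limit of surfaces whose object is $B$. By Theorem \ref{thm:classification}, these lie on a second component, whose quotient is $M_Y$.
\end{proof}

\end{document}
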